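\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{definition}{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\trans}[1]{#1^\intercal}
\newcommand{\umv}{\trans{\mathsf{u}}\mathsf{Mv}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\maj}{\mathsf{maj}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\eu}{\mathrm{e}}

\title{Lower and Upper Bounds on the Rigidity of\\ Rank One Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Natarajan Ramamoorthy and Rashtchian proved that for every subspace of dimension $\sqrt n\le r\le n/4$, some $\sqrt n\times\sqrt n$ binary matrix of rank one is at Hamming distance $\Omega(n^{3/2}/r)$ from it. Equivalently, this is a query time lower bound for the vector-matrix-vector problem in the systematic linear model with redundancy $r$. They left open whether a subspace of linear dimension can be within distance $o(n)$ of every rank one matrix.

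We improve their lower bound to $\Omega(\min\{n,\frac{n^{3/2}}{r}\log\frac nr\})$. The new bound also holds for non-linear, adaptive systematic data structures with exponentially small advantage. We then answer their question. There is a subspace of dimension $n^{1-\gamma}$ within distance $n^{1-\gamma}$ of every rank one matrix, where $\gamma=1/(\log\log n)^{O(1)}$. Consequently, the vector-matrix-vector problem over $\F_2$ can be solved with $n+o(n)$ bits of space and $n^{1-1/(\log\log n)^{O(1)}}$ bit probes.
\end{abstract}

\section{Introduction}

A set of vectors is \emph{rigid} if no subspace of small dimension is close to all of them in Hamming distance. Valiant~\cite{Valiant} introduced rigidity as an approach to circuit lower bounds, and explicit sets with the parameters he requires are still unknown. Rigidity also governs the complexity of static data structures~\cite{DGW,NR}. In particular, Natarajan Ramamoorthy and Rashtchian~\cite{NR} showed that a set is rigid exactly when inner products with its elements are hard in the systematic linear model.

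Their main example is the set $\Upsilon$ of binary rank one matrices, viewed as vectors of length $n$. This is the query set of the vector-matrix-vector problem. They proved that $\Upsilon$ is as rigid as the best explicit sets of its size then known. They had no matching upper bound, so $\Upsilon$ remained a candidate for much stronger rigidity: it could have been at distance $\Omega(n)$ from every subspace of dimension $n/2$.

We narrow the gap from both sides. First, we gain a factor $\log(n/r)$ in the lower bound for dimension $r$, and we remove the assumption that the data structure is linear. Second, we show that $\Upsilon$ does not have the strongest possible rigidity. The dimension and the distance can simultaneously be made smaller than $n$ by a factor of $n^{1/(\log\log n)^{O(1)}}$.

\subsection{Rigid sets and the systematic model}

All logarithms have base two. We write $\F^S$ for the space of vectors supported on a set $S$ of coordinates. The following notion is due to Alon, Panigrahy and Yekhanin~\cite{APY}.

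\begin{definition}[Rigid set]
A set $Q\subseteq\F_2^n$ is $(r,t)$-rigid if, for each subspace $V\subseteq\F_2^n$ of dimension at most $r$, there is an element of $Q$ at Hamming distance at least $t$ from $V$.
\end{definition}

A \emph{systematic} data structure with \emph{redundancy} $r$ keeps its input $x\in\F_2^n$ unchanged, together with $r$ further bits that are arbitrary functions of $x$. The query algorithm sees these $r$ bits for free. It has \emph{query time} $t$ if it adaptively reads at most $t$ bits of $x$. The structure is \emph{systematic linear} if the redundant bits and the output are linear functions. Let $T(Q,r)$ be the least query time of a systematic linear structure with redundancy $r$ that computes $\langle q,x\rangle$ for all $q\in Q$. Theorem~1 of~\cite{NR} states that
\begin{equation}\label{eq:equiv}
Q\text{ is }(r,t)\text{-rigid}\quad\Longleftrightarrow\quad T(Q,r)\ge t .
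\end{equation}

The classical explicit sets of size $m$ achieve $t=\Omega(\min\{n,\frac nr\log\frac mr\})$ for $r\le n/2$~\cite{APY,AC}. Recently, Alman~\cite{Alman26} gained a logarithmic factor for the Walsh--Hadamard matrix over $\F_3$ at rank $\Theta(\log^2 n)$. Zhou and Li~\cite{ZL} obtained such a gain over every finite field, at ranks up to $n^{1/2-\Omega(1)}$, for $n\times n$ matrices in which all short combinations of columns are almost unbiased. Their hypothesis fails for $\Upsilon$, where each single coordinate has constant bias.

\subsection{The vector-matrix-vector problem}

Throughout, $n=N^2$. In the $\umv$ problem, we preprocess $M\in\F_2^{N\times N}$ and must then output $\trans uMv$ for given $u,v\in\F_2^N$. This value is the inner product of $M$ with an element of
\[
\Upsilon:=\{u\trans v\mid u,v\in\F_2^N\}\subseteq\F_2^{N\times N}=\F_2^n .
\]
For $r\le n/4$, Chakraborty, Kamma and Larsen~\cite{CKL} proved that every systematic structure for this problem satisfies
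\begin{equation}\label{eq:CKL}
t=\Omega\left(\frac{n^{3/2}}{\max\{\sqrt n,r\}\cdot\log n}\right).
\end{equation}
For linear structures, Theorem~2 of~\cite{NR} removes the logarithm:
\begin{equation}\label{eq:NR}
T(\Upsilon,r)=\Omega\left(\frac{n^{3/2}}{\max\{\sqrt n,r\}}\right).
\end{equation}

In the other direction, table lookup~\cite{ADKF} saves polylogarithmic factors in the query time, but uses superlinear space. Covering codes trade a constant fraction of redundancy for a constant factor in the query time (see~\cite{RRT}). Polynomial savings are known over the Boolean semiring~\cite{LW,CKL}, by arguments that exploit large all-zero submatrices. Over $\F_2$, the paper~\cite{NR} leaves open whether a subspace of linear dimension can be within distance $o(n)$ of all of $\Upsilon$. It also asks whether linear space forces $t=\Omega(n)$ for general data structures.

\subsection{New lower and upper bounds for $\Upsilon$}

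Our first result strengthens both \eqref{eq:CKL} and \eqref{eq:NR}.

\begin{theorem}\label{thm:lower}
Let $n\ge2^{18}$ and $1\le r\le n/256$. Suppose that a possibly randomized systematic data structure with redundancy $r$ and query time $t$ computes $\trans uMv$ with probability at least $\frac12+2^{-\sqrt n/16}$, for uniformly random $M,u,v$. Then
\[
t\ \ge\ 2^{-14}\cdot\min\left\{n,\ \frac{n^{3/2}}{r}\log\frac nr\right\}.
\]
In particular, $\Upsilon$ is $(r,t)$-rigid with $t$ equal to the right-hand side.
\end{theorem}

For $r=n^c$ with $1/2<c<1$, this improves \eqref{eq:NR} by a factor $\Omega(\log n)$ and \eqref{eq:CKL} by a factor $\Omega(\log^2n)$. It also shows that the query time is $\Theta(n)$ for all $r=O(\sqrt n\log n)$. The proof is in Section~\ref{sec:lower}. Like~\cite{Alman26,ZL}, it tests against a sparse random vector and uses almost orthogonality. To handle $\Upsilon$ and non-linear structures, we add a rank estimate for sparse matrices and invert the noise operator on decision trees.

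Our second result answers the two questions above.

\begin{theorem}\label{thm:upper}
There is a constant $C$ such that the following holds for all sufficiently large $n$, with $\gamma=(\log\log n)^{-C}$. There are a subspace $V\subseteq\F_2^n$ of dimension at most $n^{1-\gamma}$ and, for each $u\in\F_2^N$, a set $S_u$ of at most $n^{1-\gamma}$ coordinates, such that
\[
u\trans v\in V+\F_2^{S_u}\qquad\text{for all }v\in\F_2^N .
\]
In particular, $T(\Upsilon,n^{1-\gamma})\le n^{1-\gamma}$.
\end{theorem}

Even when we charge for reading the redundant bits, this gives a linear data structure with $n+n^{1-\gamma}$ bits and $2n^{1-\gamma}$ non-adaptive bit probes. The probes do not depend on $v$, so they determine the whole vector $\trans uM$. The saving $n^\gamma$ exceeds $2^{(\log n)^{c}}$ for every fixed $c<1$. We have not optimized $C$. The proof occupies Sections~\ref{sec:batch} and~\ref{sec:upper}.

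The two theorems do not determine the exponent of $T(\Upsilon,r)$ when $r=\Theta(n)$. There the lower bound is still $\Omega(\sqrt n)$, and we do not prove Theorem~\ref{thm:upper} with a constant $\gamma$.

\section{Lower Bounds in the Systematic Model}\label{sec:lower}

We begin with three lemmas. Fix $p$ with $128/N\le p\le1/4$. Let $Z\in\F_2^{N\times N}$ have independent entries, each equal to $1$ with probability $p$. Call a matrix \emph{spread} if each of its submatrices with at least $N/2$ rows and at least $N/2$ columns has at least $pn/8$ ones.

The first lemma uses the fact that a matrix is determined by a row basis and a column basis, as in the count of sparse low rank matrices in~\cite{GRW}.

\begin{lemma}\label{lem:spread}
The matrix $Z$ is spread with probability at least $1-2^{-N}$. For every $A\in\F_2^{N\times N}$,
\[
\Pr[Z\text{ is spread and }\rank(A+Z)\le N/2]\le4^Np^{pn/8}.
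\]
\end{lemma}
\begin{proof}
Each of the at most $4^N$ relevant submatrices has at least $pn/4$ ones in expectation. By the Chernoff bound, it has fewer than $pn/8$ with probability at most $\eu^{-pn/32}\le\eu^{-4N}$. A union bound gives the first claim.

If $A+Z$ has rank $k\le N/2$, then it has a nonsingular $k\times k$ submatrix, on some rows $I$ and columns $J$. Fix one of the at most $4^N$ pairs $(I,J)$, and condition on all entries of $Z$ that lie in these rows or these columns. The rank condition then allows at most one value for the remaining $(N-k)\times(N-k)$ submatrix of $Z$. If $Z$ is to be spread, this value has at least $pn/8$ ones, so it occurs with probability at most $p^{pn/8}$.
\end{proof}

Write $\chi_A(u,v)=(-1)^{\trans uAv}$. For uniform $u,v$, we have $\E_{u,v}[\chi_A]=\Pr_v[Av=0]=2^{-\rank A}$.

\begin{lemma}\label{lem:corr}
Suppose that $\frac{pn}{8}\log\frac1p\ge r+3N$. Let $\mathcal G$ be a family of at most $2^r$ functions from $\F_2^N\times\F_2^N$ to $[-1,1]$. Then
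\[
\E_Z\Big[\max_{G\in\mathcal G}\big|\E_{u,v}[G\cdot\chi_Z]\big|\Big]\le3\cdot2^{-N/8}.
\]
\end{lemma}
\begin{proof}
Let $\beta=2^{-N/8}$. For $G\in\mathcal G$, let $H_G$ be the set of matrices $A$ with $|\E[G\chi_A]|\ge\beta$. Choose a maximal collection $A_1,\dots,A_k\in H_G$ whose pairwise sums have rank greater than $N/2$. For suitable signs, the Cauchy--Schwarz inequality gives
\[
k^2\beta^2\le\Big(\E\Big[G\sum_j\pm\chi_{A_j}\Big]\Big)^2\le\E\Big[\Big(\sum_j\pm\chi_{A_j}\Big)^2\Big]\le k+k^22^{-N/2}\le k+\frac{k^2\beta^2}2 .
\]
Hence $k\le2^{N/4+1}$. By maximality, each $A\in H_G$ satisfies $\rank(A+A_j)\le N/2$ for some $j$. Lemma~\ref{lem:spread} now yields
\[
\Pr\Big[Z\in\bigcup_GH_G\Big]\le2^{-N}+2^r\cdot2^{N/4+1}\cdot4^N\cdot2^{-r-3N}\le2\beta .
\]
The maximum is at most $1$ on this event and at most $\beta$ otherwise.
\end{proof}

\begin{lemma}\label{lem:noise}
If $f:\F_2^n\to\{-1,1\}$ has a decision tree of depth $t$, then there is a real function $\tilde f$ with $|\tilde f|\le2^{4pt}$ such that $\E_Z[\tilde f(M+Z)]=f(M)$ for every $M$.
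\end{lemma}
\begin{proof}
We may assume that no path reads a variable twice. Write $f$ as the sum, over the leaves, of the label times the product of the indicators $[x_j=b]$ on the path. Obtain $\tilde f$ by replacing each indicator with
\[
\frac12\left(1+\frac{(-1)^{x_j+b}}{1-2p}\right).
\]
At $x=M+Z$, this expression has expectation $[M_j=b]$. The identity follows by independence. The absolute values of the two expressions at a node sum to $1/(1-2p)\le2^{4p}$, so induction on the depth gives the bound.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

Set $p=\max\{128/N,\,p_1\}$, where $p_1=\frac{64r}{n\log(n/r)}$. Since $\log(n/r)\ge8$, we have $p_1\le8r/n\le1/32$ and $\log(1/p_1)\ge\frac12\log(n/r)$. Also $128/N\le1/4$. The function $p\log(1/p)$ increases on $(0,1/4]$, and therefore
\[
\frac{pn}8\log\frac1p\ge\max\{32N,4r\}\ge r+3N .
\]

By averaging, we may fix the randomness of the data structure. Let $\alpha(M)\in\F_2^r$ be its redundant bits. For each $\alpha\in\F_2^r$, the query algorithm on $(u,v)$ is a decision tree $f_{\alpha,u,v}$ of depth at most $t$, which we take to have outputs in $\{-1,1\}$.

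Let $M$ be uniform and put $Y=M+Z$. Then $Y$ is independent of $Z$, and $\chi_M=\chi_Y\chi_Z$. By Lemma~\ref{lem:noise},
\begin{align*}
2\cdot2^{-N/16}&\le\E_{M,u,v}\big[f_{\alpha(M),u,v}(M)\,\chi_M\big]
=\E_{M,Z,u,v}\big[\tilde f_{\alpha(M),u,v}(Y)\,\chi_Y\chi_Z\big]\\
&\le\E_Y\,\E_Z\Big[\max_\alpha\big|\E_{u,v}[\tilde f_{\alpha,u,v}(Y)\,\chi_Y\chi_Z]\big|\Big]
\le2^{4pt}\cdot3\cdot2^{-N/8}.
\end{align*}
The last step applies Lemma~\ref{lem:corr}, for each fixed $Y$, to the functions $(u,v)\mapsto2^{-4pt}\tilde f_{\alpha,u,v}(Y)\chi_Y(u,v)$. It follows that $4pt\ge N/16-1\ge N/32$. Thus $t\ge N/(128p)$, which implies the stated bound. The rigidity statement follows from \eqref{eq:equiv}.\qed

\section{Answering One Query on Many Inputs}\label{sec:batch}

Computing $\trans uM$ means taking the inner product of the same vector $u$ with many columns. Our upper bound shares probes among these columns. The following definition isolates this task.

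\begin{definition}[Scheme]
Let $\F$ be a field and $Y\subseteq\F^K$. An \emph{$\eta$-scheme} for $Y$ over $\F$ with \emph{batch size} $B$ consists of a subspace $W\subseteq\F^K\otimes\F^B$ of dimension at most $\eta KB$ and, for each $y\in Y$, a set $S_y$ of at most $\eta KB$ coordinates, such that $y\otimes\F^B\subseteq W+\F^{S_y}$.
\end{definition}

In data structure terms, the input is $X_1,\dots,X_K\in\F^B$. We store at most $\eta KB$ linear functions of it. Given $y$, we read at most $\eta KB$ of its entries and recover $\sum_iy_iX_i$ linearly. In this section we construct a scheme whose batch size is exponential in $1/\eta^{O(1)}$. It will be a component of the main construction.

\paragraph{Preliminaries.}
Call $d$ \emph{admissible} if $d=2D-1$ for a power of two $D$. For such $d$, define
\[
\maj_d(x_1,\dots,x_d)=\sum_{T\subseteq[d],\,|T|=D}\ \prod_{f\in T}x_f .
\]

\begin{lemma}\label{lem:maj}
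As polynomials over $\F_2$, $\ \maj_d(x_1+y,\dots,x_d+y)=\maj_d(x_1,\dots,x_d)+y^D$.
\end{lemma}
\begin{proof}
On the left side, a product of $D-j$ distinct variables $x_f$ has coefficient $\binom{D-1+j}{j}y^j$. The binomial coefficient is the coefficient of $z^j$ in $(1-z)^{-D}$, and this series equals $(1+z^D)^{-1}$ modulo two. For $0\le j\le D$, it is therefore odd exactly when $j=0$ or $j=D$.
\end{proof}

The next lemma is the usual splitting step in non-rigidity proofs for tensor powers (compare~\cite{AW,DE,Alman21}).

\begin{lemma}\label{lem:tensor}
Let $W\subseteq\F^A$ have dimension at most $\alpha|A|$, and let $S_1,\dots,S_d\subseteq A$ each have size at most $\beta|A|$. Let $W^{[k]}\subseteq(\F^A)^{\otimes d}$ be spanned by the product vectors with at least $k$ factors in $W$. Let $S^{[k']}$ be the set of $a\in A^d$ with $a_f\in S_f$ for at least $k'$ positions $f$. Then
\[
\dim W^{[k]}\le|A|^d\Pr[\Bin(d,\alpha)\ge k],\qquad|S^{[k']}|\le|A|^d\Pr[\Bin(d,\beta)\ge k'].
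\]
Moreover, $x_1\otimes\dots\otimes x_d\in W^{[k]}+\F^{S^{[k']}}$ whenever $x_f\in W+\F^{S_f}$ for at least $k+k'$ positions $f$.
\end{lemma}
\begin{proof}
Extend a basis of $W$ to a basis of $\F^A$. The space $W^{[k]}$ is spanned by the products of basis vectors with at least $k$ factors in $W$. Both estimates are now counts of strings. For the last claim, split each of the given $x_f$ into a part in $W$ and a part in $\F^{S_f}$, and expand. Every term has at least $k$ parts of the first kind or at least $k'$ of the second.
\end{proof}

\begin{proposition}\label{prop:inner}
For every $0<\eta<1/2$ there are integers $L\ge4$ and $B_0$, with $L$ and $\log B_0$ at most $(1/\eta)^{O(1)}$, and an $\eta$-scheme for $\F_2^L$ over $\F_2$ with batch size $B_0$.
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:inner}}

The plan is to write multiplication by $y_i$ as a sum $R_i+C_i$ of two operators. The operator $R_i$ needs fewer than half as many stored and probed values as its input has entries. The operator $C_i$ depends on the query only through coefficients that are common to all $i$, so the sum over $i$ can be precomputed. Lemma~\ref{lem:maj} then amplifies the saving. The use of shifts to align unwanted terms is in the spirit of Pudl\'ak, R\"odl and Sgall~\cite{PRS} and of zigzag codes~\cite{TWB}.

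Let $d=2D-1$ be admissible and $L=32^d$. Put $A=(\F_2^L)^9\times[9]$. For a query $y\in\F_2^L$ and $z=(z_1,\dots,z_9)\in(\F_2^L)^9$, let $p_j(z)=\langle y,z_j\rangle$. Let $e_{i,j}\in(\F_2^L)^9$ be the unit vector in coordinate $i$ of block $j$. For $i\in[L]$, define operators on $\F_2^A$ by
\begin{align*}
(R_iX)(z,j)&=\sum_{j'=1}^9p_{j'}(z+e_{i,j})\,X(z+e_{i,j}+e_{i,j'},\,j'),\\
(C_iX)(z,j)&=\sum_{j'=1}^9p_{j'}(z)\,X(z+e_{i,j}+e_{i,j'},\,j').
\end{align*}
These sums can differ only in the term $j'=j$, and we get $R_i=C_i+y_iI$.

The sets $\{(z+e_{i,j},j)\mid j\in[9]\}$, indexed by $z$, partition $A$ into groups of size nine. Each row of $R_i$ is supported on one group. If that group has index $z$, the entries of the row are $p_1(z),\dots,p_9(z)$. Let $W_i$ be spanned by the indicator vectors of the groups. It has dimension $|A|/9$ and does not depend on $y$. Let $S_{i,y}$ contain, from each group, the support of this row or its complement in the group, whichever is smaller. Then every row of $R_i$ lies in $W_i+\F_2^{S_{i,y}}$.

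If $y=0$, then $S_{i,y}$ is empty. Otherwise $(p_1(z),\dots,p_9(z))$ is uniform for uniform $z$, and
\[
\frac{|S_{i,y}|}{|A|}=\frac19\cdot\frac{2\,(1\cdot9+2\cdot36+3\cdot84+4\cdot126)}{512}=\frac{93}{256}<\frac38 .
\]

Now let the inputs $X_i$ lie in $(\F_2^A)^{\otimes d}$, so that $B_0=|A|^d$. For $T\subseteq[d]$, let $R_i^T$ apply $R_i$ to the factors in $T$ and the identity to the others. Define $C_i^T$ likewise. Operators on different factors commute, so Lemma~\ref{lem:maj} gives
\[
\sum_iy_iX_i=\sum_i\sum_{|T|=D}R_i^TX_i+\sum_{|T|=D}\sum_iC_i^TX_i .
\]

For the first sum, apply Lemma~\ref{lem:tensor} with $k=d/8$ and $k'=3d/8$. It suffices to store the inner products of $X_i$ with a basis of $W_i^{[d/8]}$ and to read $X_i$ on $S_{i,y}^{[3d/8]}$. Both $\frac18-\frac19$ and $\frac38-\frac{93}{256}$ exceed $\frac1{100}$. By Hoeffding's inequality, we store at most $\eu^{-d/5000}B_0$ values for each $i$, and we read at most this many.

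For the second sum, consider the coordinate $(z^f,j_f)_{f\in[d]}$. Expanding $C_i^TX_i$ there gives one term for each choice of $(j'_f)_{f\in T}$. This term is $\prod_{f\in T}p_{j'_f}(z^f)$, which does not depend on $i$, times an entry of $X_i$ whose position does not depend on $y$. We store the sum of these entries over $i$. Over all $T$, all coordinates and all terms, this takes at most $2^d9^dB_0=(18/32)^dLB_0$ values.

Finally, take the least admissible $d$ with $\eu^{-d/5000}+(18/32)^d\le\eta$. Then $d=O(\log(1/\eta))$. Hence $L=32^d$ and $\log B_0=d(9L+\log9)$ are polynomial in $1/\eta$.\qed

\section{Rigidity Upper Bounds for the Set of Rank One Matrices}\label{sec:upper}

Proposition~\ref{prop:inner} would already save a power of $\log n$ for $\Upsilon$. To save more, we need a much smaller batch.

\begin{proposition}\label{prop:outer}
Let $d$ be admissible and sufficiently large. Put $\lambda=\lceil\log^2d\rceil$ and $\kappa=\lfloor d/(8\lambda)\rfloor$. There are integers $K,B\le2^{d(\log d)^{O(1)}}$ and a $2^{1-\kappa}$-scheme for $\{0,1\}^K$ over $\F_{2^\lambda}$ with batch size $B$.
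\end{proposition}

\paragraph{Proof outline.}
The batch in Section~\ref{sec:batch} is large because the functions $p_j$ are linear, and each pair $(i,j)$ needs its own variable. We replace them by polynomials in few variables. Each index $i$ gets a subspace of directions. Along this subspace, the term carrying $y_i$ has degree $h$, and all other terms have much smaller degree. In place of the shifts, we differentiate with respect to $h$-th powers of the variables.

The identities of Section~\ref{sec:batch} then hold up to errors caused by carries in the exponents. Terms with many errors depend only on a small fixed set of coefficients, which we store. Terms with few errors are evaluated using Proposition~\ref{prop:inner}.

The polynomials come from the following lemma, proved in Section~\ref{sec:poly}.

\begin{lemma}\label{lem:poly}
Fix a constant $c$. Let $g$ be sufficiently large and $(\log g)^{-c}\le\epsilon<1$. There are an integer $\nu\le g(\log g)^{O(1)}$ and a power of two $h$ with $\log h=O(\log g\log\log g)$ such that the following holds. For $i\in[2^g]$ there are a matrix $J_i\in\F_2^{\nu\times g}$ of rank $g$ and polynomials $P_{i,1},\dots,P_{i,g}\in\F_2[a_1,\dots,a_\nu]$ such that, as polynomials in $a$ and $\sigma=(\sigma_1,\dots,\sigma_g)$,
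\begin{enumerate}
\item[(a)] $P_{i,e}(a+J_i\sigma)=P_{i,e}(a)+\sigma_e^h$;
\item[(b)] for $i'\ne i$, the polynomial $P_{i',e}(a+J_i\sigma)$ has total degree at most $\epsilon h$ in $\sigma$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Proposition~\ref{prop:outer}}

\paragraph{Parameters.}
Write $d=2D-1$, $q=2^\lambda$ and $\F=\F_q$. Apply Proposition~\ref{prop:inner} with $\eta=2^{-16}/\lambda$. It gives $L$ and $B_0$ with $L,\log B_0\le(\log d)^{O(1)}$. Every $x\in\F^L$ is an $\F$-linear combination of $\lambda$ vectors from $\F_2^L$. Extending scalars and taking the union of their probe sets, we obtain a $2^{-16}$-scheme for all of $\F^L$:
\begin{equation}\label{eq:inner}
x\otimes\F^{B_0}\subseteq W+\F^{S_x}\qquad\text{for all }x\in\F^L .
\end{equation}

Apply Lemma~\ref{lem:poly} with $g=dL$ and $\epsilon=\kappa^2/(12Dg)$, noting that $1/\epsilon\le(\log g)^{O(1)}$. We have $\log h=o(\lambda)$. For large $d$, it follows that $h$ divides $q$, that $g\le q$, and that
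\begin{equation}\label{eq:params}
\frac hq+\frac{D\epsilon}{\kappa}\le\frac{\kappa}{6g}.
\end{equation}
Set $K=2^g$ and $B=q^\nu(LB_0)^d$. Both have the required size.

We index the entries of each input $X_i\in\F^B$ as $X_i(a,l,b)$, with $a\in\F^\nu$, $l\in[L]^d$ and $b\in[B_0]^d$. We identify $[g]$ with $[d]\times[L]$. For a query $y\in\{0,1\}^K$, define the functions
\[
p_e=\sum_{i=1}^Ky_iP_{i,e}:\ \F^\nu\to\F\qquad(e\in[d]\times[L]).
\]

\paragraph{The operators.}
Fix $i$. Independently of $y$, choose a complement of the image of $J_i$ in $\F^\nu$. Write $a=J_i\sigma+w$ with $w$ in this complement. By Lemma~\ref{lem:poly},
\begin{equation}\label{eq:signal}
p_e=y_i\sigma_e^h+\rho_e(\sigma,w),\qquad\deg_\sigma\rho_e\le\epsilon h .
\end{equation}
Every function on $\F^\nu$ has a unique expansion $\sum_\xi\sigma^\xi\phi_\xi(w)$ over $\xi\in\{0,\dots,q-1\}^g$. For these $\xi$, define a linear operator $\partial_e$ by
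\[
\partial_e\big(\sigma^\xi\phi(w)\big)=\lfloor\xi_e/h\rfloor\cdot\sigma^{\xi-h\mathbf 1_e}\phi(w),
\]
where $\mathbf 1_e$ is a unit vector and the right side is zero if $\xi_e<h$. This operator depends on $i$ but not on $y$. It acts only on the variable $\sigma_e$. In particular, the operators $\partial_e$ commute. Also, $(\partial_eX)(a)$ is a linear combination of the values of $X$ at the points that differ from $a$ only in $\sigma_e$.

Given $l,l'\in[L]^d$ and $T\subseteq[d]$, we abbreviate
\[
\partial^T=\prod_{f\in T}\partial_{(f,l_f)},\qquad p^T=\prod_{f\in T}p_{(f,l'_f)},\qquad\delta^T=\prod_{f\in T}\delta_f,\quad\text{where }\delta_f=y_i\cdot[l_f=l'_f].
\]
Functions act as multiplication operators. Observe that $\partial^T$ does not depend on $l'$. Write $l'\sim_Tl$ if $l'$ and $l$ agree outside $T$. Define operators on $\F^B$ by
\[
(C_{i,T}X)(\cdot,l,b)=\sum_{l'\sim_Tl}p^T\partial^TX(\cdot,l',b),\qquad
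R_{i,T}=\sum_{T'\subseteq T}y_i^{|T\setminus T'|}\,C_{i,T'} .
\]
Thus $C_{i,\emptyset}=I$. Substitute $y_i$ for $y$ in Lemma~\ref{lem:maj}, and apply the linear map that sends each monomial $\prod_{f\in T}x_f$ to $C_{i,T}$. This gives $\sum_{|T|=D}R_{i,T}=\sum_{|T|=D}C_{i,T}+y_iI$, and hence
\begin{equation}\label{eq:split}
\sum_iy_iX_i=\sum_i\sum_{|T|=D}R_{i,T}X_i+\sum_{|T|=D}\sum_iC_{i,T}X_i .
\end{equation}

\paragraph{The common part.}
For each pair $(T,l)$, we store the array $\sum_i\partial^TX_i$, where each summand uses the operator belonging to $i$. The functions $p^T$ do not depend on $i$, so these arrays determine the second sum in \eqref{eq:split}. Since $L\ge4$, we have $K=2^{dL}\ge(4L)^d$. The number of stored values is therefore at most
\begin{equation}\label{eq:cost1}
(2L)^dB\le2^{-d}KB .
\end{equation}

\paragraph{Reordering the remaining part.}
It remains to compute $R_{i,T}X_i$ for each $i$ and each $T$ of size $D$. We will move most of the derivatives to the left, where the query algorithm can apply them after reading. For $U\subseteq T$ and $l'\sim_Tl$, define
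\[
E_U=\sum_{U=U_1\sqcup U_2\sqcup U_3}\delta^{U_3}\,\partial^{U_1}\,p^{T\setminus U_3}\,\partial^{U_2}.
\]
We claim that
\begin{equation}\label{eq:reorder}
(R_{i,T}X_i)(\cdot,l,b)=\sum_{U\subseteq T}\partial^{T\setminus U}\sum_{l'\sim_Tl}E_U\,X_i(\cdot,l',b).
\end{equation}
Indeed, fix $l'$ and disjoint sets $U_2,U_3\subseteq T$. On the right side, the operator $\delta^{U_3}\partial^{T\setminus(U_2\cup U_3)}p^{T\setminus U_3}\partial^{U_2}$ appears once for each $U_1\subseteq T\setminus(U_2\cup U_3)$. In characteristic two, only the terms with $U_2\cup U_3=T$ survive. Their sum is $\sum_{T'\subseteq T}\delta^{T\setminus T'}p^{T'}\partial^{T'}$, which is the $(l,l')$ block of $R_{i,T}$.

So it suffices to compute the inner sum in \eqref{eq:reorder} for each $U$. We distinguish two cases.

\paragraph{Terms with $|U|\ge2\kappa$.}
Let $\theta=D\epsilon h/\kappa$. Call a coordinate $e$ of an exponent vector $\xi$ \emph{critical} if $\xi_e\ge q-h$ or $(\xi_e\bmod h)\ge h-\theta$.

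\begin{lemma}\label{lem:carry}
If $|U|\ge2\kappa$ and $\xi$ has fewer than $\kappa$ critical coordinates, then $E_U(\sigma^\xi\phi(w))=0$ for every $\phi$.
\end{lemma}
\begin{proof}
Put $x_f=y_i\sigma_{(f,l'_f)}^h$, and expand each product $p^{T\setminus U_3}$ using \eqref{eq:signal}. Group the terms by the set $Y\subseteq T$ of positions at which $\rho_{(f,l'_f)}$ is chosen in place of $x_f$. For a given $Y$, the partitions of $U$ that occur are those with $U_3\cap Y=\emptyset$. Next, expand $\prod_{f\in Y}\rho_{(f,l'_f)}$ into terms $\sigma^\alpha\psi(w)$. Each has $\sum_e\alpha_e\le D\epsilon h=\kappa\theta$.

Fix $Y$ and one such term. Let $\mu_f$ be the part of $\sigma^\alpha$ in the variables $\sigma_{(f,1)},\dots,\sigma_{(f,L)}$. The sum over the partitions of $U$ factors as $\psi(w)$ times a tensor product of $d$ operators, one for each of these groups of variables. For $f\in U$ and $e=(f,l_f)$, the factor is
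\begin{equation}\label{eq:factor}
\partial_e\mu_f+\mu_f\partial_e\quad\text{if }f\in Y,\qquad\qquad
\partial_e\mu_fx_f+\mu_fx_f\partial_e+\delta_f\mu_f\quad\text{if }f\notin Y .
\end{equation}

Fewer than $\kappa$ coordinates have $\alpha_e>\theta$, and fewer than $\kappa$ are critical. Hence there is an $f\in U$ such that $e=(f,l_f)$ is not critical and $\alpha_e\le\theta$. For this $e$,
\[
\lfloor(\xi_e+\alpha_e)/h\rfloor=\lfloor\xi_e/h\rfloor=:j\le q/h-2 .
\]
In particular $\xi_e+\alpha_e+h<q$, so no exponent of $\sigma_e$ needs to be reduced when we apply \eqref{eq:factor} to $\sigma^\xi$. Multiplication by any other variable commutes with $\partial_e$.

If $f\in Y$, the two terms in \eqref{eq:factor} are therefore equal on $\sigma^\xi$. If $f\notin Y$ and $l'_f\ne l_f$, the first two terms are equal on $\sigma^\xi$ and $\delta_f=0$. If $f\notin Y$ and $l'_f=l_f$, the three terms are $j+1$, $j$ and $1$ times $y_i\mu_f\sigma^\xi$. In each case the sum is zero, so the tensor product vanishes on $\sigma^\xi\phi(w)$.
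\end{proof}

For every $i,l',b$, we store the coefficient functions $\phi_\xi$ of $X_i(\cdot,l',b)$ for all $\xi$ with at least $\kappa$ critical coordinates. By Lemma~\ref{lem:carry}, these determine all terms with $|U|\ge2\kappa$, for every query. For uniform $\xi$, the coordinates are independent, and by \eqref{eq:params} each is critical with probability at most $\kappa/(6g)$. The number of stored values is thus at most
\begin{equation}\label{eq:cost2}
\binom g\kappa\Big(\frac\kappa{6g}\Big)^\kappa KB\le2^{-\kappa}KB .
\end{equation}

\paragraph{Terms with $|U|<2\kappa$.}
Call $a,a'\in\F^\nu$ \emph{close} if they have the same $w$ and differ in at most $2\kappa$ coordinates of $\sigma$. Each point is close to at most $(gq)^{2\kappa}\le q^{4\kappa}\le2^{d/2}$ points.

In the inner sum of \eqref{eq:reorder}, fix a partition of $U$ and the coordinates of $l'$ outside $T\setminus U$. What remains is
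\[
\delta^{U_3}\,\partial^{U_1}\,p^{U\setminus U_3}\sum_{(l'_f)_{f\in T\setminus U}}p^{T\setminus U}\,\partial^{U_2}X_i(\cdot,l',b).
\]
The operator $\partial^{U_2}$ acts on fewer than $2\kappa$ variables and does not depend on $l'$. Hence the expression is a linear function of the values
\begin{equation}\label{eq:values}
\sum_{(l'_f)_{f\in T\setminus U}}\Big(\prod_{f\in T\setminus U}p_{(f,l'_f)}(a)\Big)X_i(a',l',b),\qquad a\text{ and }a'\text{ close}.
\end{equation}

View the slice $X_i(a',\cdot,\cdot)$ as an element of $(\F^L\otimes\F^{B_0})^{\otimes d}$. Then \eqref{eq:values} is its inner product with a product vector. For $f\in T\setminus U$, the $f$-th factor of this vector lies in $x_f(a)\otimes\F^{B_0}$, where
\[
x_f(a)=\big(p_{(f,1)}(a),\dots,p_{(f,L)}(a)\big)\in\F^L .
\]
By \eqref{eq:inner}, that factor lies in $W+\F^{S_f}$ with $S_f=S_{x_f(a)}$. Since $|T\setminus U|\ge D-2\kappa\ge d/4$, Lemma~\ref{lem:tensor} applies with $k=k'=d/8$. Both of its tail probabilities are at most $2^d(2^{-16})^{d/8}=2^{-d}$.

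Accordingly, we store the inner products of every slice with a basis of $W^{[d/8]}$. This takes at most
\begin{equation}\label{eq:cost3}
2^{-d}KB
\end{equation}
values. The set $S^{[d/8]}$ depends only on $y$ and $a$. On a query, we read each slice $X_i(a',\cdot,\cdot)$ on these sets, for all $a$ close to $a'$. This determines all the values \eqref{eq:values}, and it reads at most $2^{d/2}\cdot2^{-d}KB\le2^{-\kappa}KB$ entries.

By \eqref{eq:cost1}, \eqref{eq:cost2} and \eqref{eq:cost3}, the total number of stored values is at most $2^{1-\kappa}KB$. All of them are linear functions of the input that do not depend on $y$, and every step of the recovery is linear.\qed

\subsection{Proof of Lemma~\ref{lem:poly}}\label{sec:poly}

We run the parallel decoder of an expander code (see Sipser and Spielman~\cite{SS}) symbolically, using $\maj$ for its votes. The resulting polynomials respond exactly to shifts by codewords, and they have low degree in every small set of variables. We then place copies of them on the sets of a Nisan--Wigderson design~\cite{NW}.

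Let $\tau=\lceil\log g\rceil$. Let $D_0$ be the least power of two with $D_0\ge11\tau/\epsilon$. Set
\[
d_0=2D_0-1,\qquad k=200d_0^4g,\qquad h=D_0^\tau .
\]
Then $d_0\le(\log g)^{O(1)}$ and $\log h=O(\log g\log\log g)$.

\paragraph{The code.}
Take $k$ variables and $d_0$ groups of $k/(2d_0)$ checks. Join each variable to one uniformly random check in each group, independently. For a set $U$ of $j$ variables, expose its edges one at a time. Call an edge a \emph{repeat} if an earlier one ends at the same check. Each edge is a repeat with conditional probability at most $2d_0j/k$. The probability that some set of size $1\le j\le2g$ has at least $2j$ repeats is at most
\[
\sum_{j=1}^{2g}\binom kj\binom{d_0j}{2j}\Big(\frac{2d_0j}k\Big)^{2j}\le\sum_{j=1}^{2g}\Big(\frac{\eu^3d_0^4j}{k}\Big)^j\le\sum_{j\ge1}4^{-j}<1 .
\]
Fix a graph with no such set. A check with $s\ge2$ neighbors in $U$ accounts for $s-1\ge s/2$ repeats. Therefore:
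\begin{equation}\label{eq:expand}
\text{if }1\le|U|\le2g\text{, fewer than }4|U|\text{ edges join }U\text{ to checks with two or more neighbors in }U.
\end{equation}
We identify each check with its set of neighbors. The $k/2$ parity checks define a binary code of dimension at least $g$. Choose a matrix $J\in\F_2^{k\times g}$ whose columns are codewords, and positions $j_1,\dots,j_g$, such that $(J\sigma)_{j_e}=\sigma_e$ for all $e$.

\paragraph{The decoder.}
Define polynomials in $a=(a_1,\dots,a_k)$ by $z_j^{(0)}=a_j$ and
\[
z_j^{(s+1)}=\maj_{d_0}\Big(\sum_{j'\in c\setminus\{j\}}z_{j'}^{(s)}\ :\ c\text{ a check containing }j\Big).
\]
The degree of $z_j^{(s)}$ is at most $D_0^s$. Let $x=J\sigma$. We claim that
\begin{equation}\label{eq:shift}
z_j^{(s)}(a+x)=z_j^{(s)}(a)+x_j^{D_0^s}.
\end{equation}
This is clear for $s=0$. Suppose it holds for $s$. Raising to the power $D_0^s$ is additive and $x$ satisfies every check. Hence each argument of $\maj_{d_0}$ changes by $\sum_{j'\in c\setminus\{j\}}x_{j'}^{D_0^s}=x_j^{D_0^s}$. Lemma~\ref{lem:maj} gives the claim for $s+1$.

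Next, let $F_0$ be any set of fewer than $g$ variables. Let $F_{s+1}$ consist of the variables $j$ that lie in at least $12$ checks meeting $F_s\setminus\{j\}$. We show by induction that $|F_{s+1}|\le|F_s|/2$. This is immediate if $F_s$ is empty. Otherwise, if it fails, choose $F\subseteq F_{s+1}$ of size $\lfloor|F_s|/2\rfloor+1$ and put $U=F_s\cup F$. Then $|U|\le2g$ and $|U|\le3|F|$. At least $12|F|\ge4|U|$ edges join $U$ to checks with two or more neighbors in $U$, contradicting \eqref{eq:expand}. It follows that $F_\tau$ is empty.

For $j\notin F_s$, the total degree of $z_j^{(s)}$ in the variables of $F_0$ is at most $11sD_0^{s-1}$. This is clear for $s=0$. If $j\notin F_{s+1}$, then at most $11$ arguments of $\maj_{d_0}$ involve an index from $F_s$, and these have degree at most $D_0^s$. By induction, the others have degree at most $11sD_0^{s-1}$ in $F_0$. A product of $D_0$ distinct arguments thus has degree at most $11(s+1)D_0^s$ in $F_0$, as required. Taking $s=\tau$, we conclude:
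\begin{equation}\label{eq:lowdeg}
\text{each }z_j^{(\tau)}\text{ has degree at most }11\tau h/D_0\le\epsilon h\text{ in any set of fewer than }g\text{ variables.}
\end{equation}

\paragraph{The design.}
Let $\Sigma$ be an alphabet of size $6k/g$. A random word in $\Sigma^k$ agrees with a fixed word in at least $g$ positions with probability at most $\binom kg|\Sigma|^{-g}\le2^{-g}$. So we can greedily choose $2^g$ words $\omega_i$, any two of which agree in fewer than $g$ positions.

Use $\nu=k|\Sigma|\le g(\log g)^{O(1)}$ variables, indexed by $[k]\times\Sigma$. Let $P_{i,e}$ be $z_{j_e}^{(\tau)}$ evaluated at the $k$ variables $(j,\omega_i(j))$. Let $J_i$ be the matrix that places $J\sigma$ on these variables and zero elsewhere. Part (a) is \eqref{eq:shift}. For $i'\ne i$, the shift $J_i\sigma$ affects fewer than $g$ variables of $P_{i',e}$, so part (b) follows from \eqref{eq:lowdeg}.\qed

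\subsection{Proof of Theorem~\ref{thm:upper}}

Let $C_1$ be a constant with $\log K,\log B\le d(\log d)^{C_1}$ in Proposition~\ref{prop:outer}. Choose the largest admissible $d\le\log N/(\log\log N)^{C_1}$. Then $K,B\le N$, and the scheme has $\eta=2^{1-\kappa}$, where
\[
\kappa=\Omega\left(\frac{\log n}{(\log\log n)^{C_1+2}}\right),\qquad\lambda=O\big((\log\log n)^2\big).
\]

Pad the matrices with zero rows and columns so that they divide into $K\times B$ blocks. The padded matrices have at most $4n$ entries. Each block of $u\trans v$ has the form $y\otimes v'$, where $y\in\{0,1\}^K$ is a segment of the padded vector $u$. Apply the scheme to every block, take the direct sum of the subspaces, and delete the padded coordinates. With $\F=\F_{2^\lambda}$, we obtain a subspace $V'\subseteq\F^n$ of dimension at most $4\eta n$ and sets $S_u$ of size at most $4\eta n$, such that $u\trans v\in V'+\F^{S_u}$ for all $u,v\in\F_2^N$.

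Let $\pi:\F\to\F_2$ be an $\F_2$-linear map with $\pi(1)=1$, and apply it entrywise. It fixes $u\trans v$ and does not enlarge supports. Hence $V=\pi(V')$ satisfies $u\trans v\in V+\F_2^{S_u}$. The dimension of $V$ over $\F_2$ is at most $4\lambda\eta n$. For $C=C_1+3$ and large $n$, this is at most $n^{1-\gamma}$. The bound on $T(\Upsilon,n^{1-\gamma})$ follows from \eqref{eq:equiv}.\qed

\end{document}
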